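\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bn}{\mathbf n}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Invariants of large matrices]{On the Number of Invariants of Several Large Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the polynomial invariants of degree $n$ of $d\ge2$ matrices of size $N$, when $n$ is of order $N^2$. The ratio of this number to its value at $N=\infty$ falls from $1$ to $0$ at $n=N^2/4$, in a window of width $N^{4/3}$, along the Tracy--Widom distribution function. This holds for all fixed proportions of the partial degrees in which at least two matrices take part. Above the threshold we find the entropy and show that the transition is of third order. These results prove a conjecture of Berenstein and Yan. Below the threshold we find the exponential rate of the proportion of trace relations, which has a further transition. We also obtain the Tracy--Widom law, and the Lee--Yang zeros nearest the Hagedorn point, for free $U(N)$ gauge theories with adjoint fields. The proofs rest on a comparison with the longest increasing subsequence of a random permutation.
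\end{abstract}

\maketitle

\section{{\bf Introduction}}

Fix $d\ge2$, and let $GL_N(\C)$ act by simultaneous conjugation on $d$-tuples $(X_1,\dots,X_d)$ of $N\times N$ matrices. For $\bn=(n_1,\dots,n_d)$ put $n=|\bn|=\sum n_i$, and let $a_N(\bn)$ be the dimension of the space of invariant polynomials of degree $n_i$ in $X_i$. This space is spanned by products of traces of words in the $X_i$. The products are linearly independent when $N\ge n$, and in general the relations among them follow from the Cayley--Hamilton theorem \cite{Pr,Ra}. Let $a(\bn)$ be the number of such products, so that
\[
 r_N(\bn)=a(\bn)-a_N(\bn)
\]
is the number of independent \emph{trace relations}. For instance, there are four products of multidegree $(2,1)$. For $N=2$ they satisfy the single relation
\[
 2\Tr X^2Y-2\Tr X\Tr XY-\Tr X^2\Tr Y+(\Tr X)^2\Tr Y=0 ,
\]
so $a_2(2,1)=3$. Our aim is to describe $a_N(\bn)$ when $n$ and $N$ are both large.

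For fixed $N$ the generating function of $a_N(\bn)$ is rational, but it has been computed only for small $N$ (see \cite{Dj,KW}). It is also the partition function of the simplest free gauge theory, with $n$ as the energy and the $n_i$ as charges. Sundborg \cite{Su} and Aharony et al.\ \cite{AMMPV} found by a saddle point calculation that such theories deconfine at the Hagedorn temperature, where the mean energy jumps by an amount of order $N^2$. Liu \cite{Li} related the fine structure of this transition to the Gross--Witten model \cite{GW}, working with a truncated action.

The energies inside the jump are not resolved by the large $N$ free energy, and one has to count at fixed $\bn$. Berenstein and Yan \cite{BY} conjectured for $d=2$ that $\log a_N(\bn)$ agrees to leading order with $\log a(\bn)$ up to $n=N^2/4$ and departs from it there, \emph{whatever the ratio $n_1/n_2$}. Their argument uses the shape of the diagrams with the largest Littlewood--Richardson coefficients \cite{PPY}. They expected the threshold to be accurate to $O(N)$, and from computations with $n\le34$ they estimated a critical exponent of about $1.77$. Further physical arguments for the value $N^2/4$, and related work, can be found in \cite{OR,SW}. Kristensson and Wilhelm \cite{KW} observed for $N\le7$ that zeros of the partition function appear to close in on the Hagedorn point. We know of no earlier proof of these predictions.

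\bigskip
To state the results, let $L_n$ be the length of the longest increasing subsequence of a uniform permutation of $n$ letters, and let $F$ be the GUE Tracy--Widom distribution function \cite{TW}. Baik, Deift and Johansson \cite[Theorem 1.1]{BDJ} proved that
\begin{equation}\label{e-bdj}
 \lim_{n\to\infty}\PP(L_n\le 2\sqrt n+tn^{1/6})=F(t),\qquad t\in\mathbb R .
\end{equation}
Write $M(\bn)=n!/\prod n_i!$. For a probability vector $q=(q_1,\dots,q_d)$ set
\[
 p_k(q)=\sum_i q_i^k,\qquad q_*=\max_i q_i,\qquad H(q)=-\sum_i q_i\log q_i .
\]

\begin{thm}\label{thm1}
For each $\delta>0$ there is a constant $C=C(d,\delta)$ such that, whenever $\max n_i\le(1-\delta)n$,
\begin{equation}\label{e-W1}
 \sum_{N\ge1}\Bigl|\frac{a_N(\bn)}{a(\bn)}-\PP(L_n\le N)\Bigr|\le C .
\end{equation}
If $N\to\infty$, $\bn/n\to q$ with $q_*<1$, and $n=N^2/4-(t+o(1))(N/2)^{4/3}$, then
\begin{equation}\label{e-tw}
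 \frac{a_N(\bn)}{a(\bn)}\to F(t),\qquad
 \frac{a_N(\bn)}{M(\bn)}\to F(t)\prod_{k\ge2}\frac1{1-p_k(q)} .
\end{equation}
\end{thm}

Thus the transition has width $N^{4/3}$ rather than $N$. Although relations exist from degree $N+1$ on, they form a vanishing proportion of all products until $n$ is close to $N^2/4$. The next theorem measures this proportion. For $\xi\ge2$ let
\[
 I(\xi)=2\xi\cosh^{-1}(\xi/2)-2\sqrt{\xi^2-4}.
\]
It is known \cite{Se}, \cite[Theorem 2]{DZ} that
\begin{equation}\label{e-upper}
 \lim_{n\to\infty}n^{-1/2}\log\PP(L_n>\xi\sqrt n)=-I(\xi),\qquad \xi>2 .
\end{equation}

\begin{thm}\label{thm2}
Let $n\to\infty$, $N/\sqrt n\to\xi\in(2,\infty)$ and $\bn/n\to q$ with $q_*<1$. Put $\xi_*=q_*^{1/2}+q_*^{-1/2}$. Then
\[
 -\frac1{\sqrt n}\log\frac{r_N(\bn)}{a(\bn)}\longrightarrow
 \begin{cases}
  I(\xi),& \xi\le\xi_*,\\
  I(\xi_*)+(\xi-\xi_*)\log(1/q_*),& \xi\ge\xi_* .
 \end{cases}
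\]
\end{thm}

So there is a second critical degree, $n=N^2q_*/(1+q_*)^2$, and this one does depend on the charges. For two matrices of equal degree it is $2N^2/9$. Below it, relations are exponentially more numerous than the comparison with $L_n$ would suggest.

We turn to large degrees. For a probability measure $\sigma$ on the unit circle, with Fourier coefficients $\sigma_k$, define
\[
 A_x(\sigma)=\sum_{k\ge1}\frac{x^k|\sigma_k|^2}k,\qquad
 \cE(\sigma)=\sum_{k\ge1}\frac{|\sigma_k|^2}k,\qquad
 G_\sigma(t)=\inf_{0<x<1}\bigl(A_x(\sigma)-t\log x\bigr).
\]

\begin{thm}\label{thm3}
Let $N\to\infty$ and $n_i/N^2\to c_i>0$ for each $i$. Put $c=\sum c_i$ and $q=\bc/c$. Then
\begin{equation}\label{e-var}
 \frac1{N^2}\log a_N(\bn)\longrightarrow
 \cS(\bc):=\max_\sigma\Bigl(\sum_{i=1}^dG_\sigma(c_i)-\cE(\sigma)\Bigr).
\end{equation}
We have $\cS(\bc)=cH(q)$ for $c\le\frac14$, and $\cS(\bc)<cH(q)$ for $c>\frac14$. As $c\downarrow\frac14$ with $q$ fixed,
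\begin{equation}\label{e-third}
 \cS(\bc)=cH(q)-\bigl(\tfrac43+o(1)\bigr)\bigl(c-\tfrac14\bigr)^3 .
\end{equation}
\end{thm}

Theorems \ref{thm1} and \ref{thm3} prove the conjecture of \cite{BY}, for every $d$. By \eqref{e-third}, the inverse temperature, measured by the difference quotient of $\cS$ from the critical point, leaves $H(q)$ quadratically. The exponent estimated in \cite{BY} is therefore $2$. We do not obtain a closed form for $\cS$ when $c>1/4$, and we do not study its smoothness there. For $d=2$, $a_N(\bn)$ is the sum of the squares of the Littlewood--Richardson coefficients $c^\lambda_{\mu\nu}$ with $|\mu|=n_1$, $|\nu|=n_2$ and at most $N$ rows. There are at most $(n+1)^{3N}$ of these, so the largest one is $\exp((\cS(\bc)/2+o(1))N^2)$ (compare \cite{PPY}).

\bigskip
The method extends to general free gauge theories. Let $V_B$ and $V_F$ be vector spaces graded by the positive integers, whose Hilbert series $f_B$ and $f_F$ converge in the unit disc. Assume that $\dim(V_B\oplus V_F)\ge2$ and that the degrees which occur have greatest common divisor $1$. Let $b_N(n)$ be the dimension of the space of $GL_N(\C)$-invariants of degree $n$ in
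$\operatorname{Sym}(V_B\otimes\mathfrak{gl}_N)\otimes\bigwedge(V_F\otimes\mathfrak{gl}_N)$, and put $Z_N(x)=\sum_n b_N(n)x^n$. Set
\[
 f=f_B+f_F,\qquad f_k(x)=f_B(x^k)+(-1)^{k+1}f_F(x^k).
\]
The Hagedorn point is the solution $x_H\in(0,1)$ of $f(x_H)=1$. Finally, let
\[
 \kappa=x_Hf'(x_H),\qquad K=\prod_{k\ge2}\bigl(1-f_k(x_H)\bigr)^{-1}.
\]

\begin{thm}\label{thm4}
\emph{(i)} As $n\to\infty$, uniformly in $N$,
\[
 x_H^n\,b_N(n)=\frac K\kappa\,F\Bigl(\frac{N-2\sqrt{n/\kappa}}{(n/\kappa)^{1/6}}\Bigr)+o(1).
\]
\emph{(ii)} As $N\to\infty$, locally uniformly in $\zeta\in\C$,
\[
 N^{-2}Z_N\bigl(x_He^{\zeta/N^2}\bigr)\to K\,\frac{e^{\kappa\zeta/4}-1}{\kappa\zeta}.
\]
Hence the zeros of $Z_N$ within distance $O(N^{-2})$ of $x_H$ are simple for large $N$, and they lie at
$x_H\exp\bigl((8\pi ij/\kappa+o(1))N^{-2}\bigr)$, $j=\pm1,\pm2,\dots$.
\end{thm}

The case $f_B=dx$, $f_F=0$ is that of $d$ matrices graded by total degree, and includes the model whose zeros are plotted in \cite{KW}. For free $\mathcal N=4$ super Yang--Mills theory on the unit three-sphere, with $n$ equal to twice the energy, $f(x)=2x^2(3-x)/(1-x)^3$ \cite{Su,AMMPV}. Here $x_H=2-\sqrt3$ and $\kappa=3$, so the transition takes place at energy $3N^2/8$.

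There is also a consequence for polynomial identities. Let $\pi_N(n)$ be the dimension of the span of the $d^n$ products $X_{i_1}\cdots X_{i_n}$, viewed as matrix-valued functions. Then $d^n-\pi_N(n)$ counts the identities of $N\times N$ matrices of degree $n$ in $d$ variables. (See \cite{NV} for the role of $\pi_N(n)$ in the theory of matrix product states.)

\begin{cor}\label{cor}
Let $n\to\infty$ and $N/\sqrt n\to\xi\in(0,\infty)$. Then $\pi_N(n)/d^n$ tends to $1$ if $\xi>2$, and to $0$ if $\xi<2$.
\end{cor}

\bigskip
Our starting point is that $a_N(\bn)/a(\bn)$ is the probability that a certain random Young diagram has at most $N$ rows. The law of this diagram is a mixture of the squared and normalized columns of the character table of $S_n$. The column of the identity gives the Plancherel measure, but the other columns carry a positive proportion of the weight. The main step is to show that they change the number of rows by only $O(1)$ on average. Above the threshold we use a second representation, in which the integrand over $U(N)$ remains nonnegative after the multidegree has been fixed.

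Section \ref{s-char} contains the exact formulae. Sections \ref{s-crit}, \ref{s-below} and \ref{s-above} treat the three ranges of $n$, and Section \ref{s-gen} treats general theories. The theorems are deduced in Section \ref{s-pf}. The Appendix proves an identity used in Section \ref{s-below}.

\medskip
\textbf{Notational remarks}: $C$ denotes a positive constant that may change from line to line. We write $\ell(\lambda)$ for the number of rows of a partition $\lambda$, $m_k(\rho)$ for the number of parts of $\rho$ equal to $k$, and $z_\rho=\prod_k k^{m_k}m_k!$. The symbol $[x^\bn]$ extracts a coefficient, $\be_i$ is the $i$th unit vector, and $dU$ is Haar probability measure on $U(N)$. Standard facts on symmetric functions are taken from \cite[Chapter I]{Ma}.

\section{{\bf Characters and Matrix Integrals}}\label{s-char}

The formulae of this section are classical; see, for example, \cite{Fo}. The Schur functions $s_\lambda$ are orthonormal for the Hall inner product. The power sums $p_\rho=\sum_\lambda\chi^\lambda_\rho s_\lambda$ are orthogonal, with squared norm $z_\rho$. Hence
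\[
 \PP_\rho(\lambda)=(\chi^\lambda_\rho)^2/z_\rho
\]
is a probability measure on the partitions of $|\rho|$. It is invariant under transposition. Under $\PP_{1^n}$, the variable $\ell(\lambda)$ has the law of $L_n$, by the Robinson--Schensted correspondence. Orthogonality of the characters of $U(N)$ gives
\begin{equation}\label{e-mom}
 \int|p_\rho(U)|^2dU=z_\rho\,\PP_\rho(\ell\le N).
\end{equation}
By the Molien--Weyl formula, with $x=(x_1,\dots,x_d)$,
\begin{equation}\label{e-MW}
 \sum_\bn a_N(\bn)x^\bn=\int\exp\Bigl(\sum_{k\ge1}\frac{p_k(x)}k|\Tr U^k|^2\Bigr)dU
 =\sum_\rho p_\rho(x)\,\PP_\rho(\ell\le N).
\end{equation}
Put $W_\rho=[x^\bn]p_\rho(x)\ge0$ and $g_\lambda(\bn)=\sum_{\rho\vdash n}W_\rho\PP_\rho(\lambda)$. Then $W_{1^n}=M(\bn)$, $a(\bn)=\sum_\rho W_\rho$, and
\begin{equation}\label{e-mix}
 a_N(\bn)=\sum_{\rho\vdash n}W_\rho\,\PP_\rho(\ell\le N),\qquad
 r_N(\bn)=\sum_{\ell(\lambda)>N}g_\lambda(\bn)=\sum_{\lambda_1>N}g_\lambda(\bn).
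\end{equation}

For the second representation, let $\sigma_U$ be the empirical eigenvalue measure of $U$, and put $B_m(U)=\sum_{\mu\vdash m}|s_\mu(U)|^2\ge0$. The Cauchy identity and \eqref{e-MW} give
\begin{equation}\label{e-B}
 \sum_{m\ge0}x^mB_m(U)=e^{N^2A_x(\sigma_U)}\quad(0<x<1),\qquad
 a_N(\bn)=\int\prod_{i=1}^dB_{n_i}(U)\,dU .
\end{equation}

\begin{lem}\label{lem-mono}
We have $a_N(\bn+\be_i)\ge a_N(\bn)$ and $r_{N+1}(\bn+\be_i)\ge r_N(\bn)$.
\end{lem}

\begin{proof}
The first inequality holds because multiplication by $\Tr X_i$ is injective. For the second, take $R>n$ and let $GL_R\times GL_R$ act on $\operatorname{Sym}(\C^d\otimes\C^R\otimes\C^R)$. The part of multidegree $\bn$ has character $\sum_\rho W_\rho\,p_\rho(y)p_\rho(y')/z_\rho$. Thus $g_\lambda(\bn)$ is the dimension of its space of highest weight vectors of weight $(\lambda,\lambda)$. Multiplication by the $(1,1)$ entry of the $i$th matrix is injective. It preserves highest weight vectors, and it adds a box to the first row of $\lambda$. Now use the last sum in \eqref{e-mix}.
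\end{proof}

\section{$\mathbf{n\sim N^2/4}$}\label{s-crit}

For two cycle types $\rho$ and $\rho'$, not necessarily of the same size, put
\[
 D(\rho,\rho')=\sum_{N\ge0}\bigl|\PP_\rho(\ell\le N)-\PP_{\rho'}(\ell\le N)\bigr| .
\]
This is the supremum of $|\E_\rho\psi(\ell)-\E_{\rho'}\psi(\ell)|$ over all $1$-Lipschitz functions $\psi$. The next lemma is the key estimate. For $k=1$ and $\rho=1^m$ it gives the bound $\E L_{m+1}-\E L_m\le(m+1)^{-1/2}$ of Vershik and Kerov \cite{VK}.

\begin{lem}\label{lem-stab}
For every partition $\rho$ and every $k\ge1$,
\[
 D(\rho\cup k,\rho)\le \frac{k}{\sqrt{m_k(\rho)+1}} .
\]
In particular, $D(1^m\cup\nu,1^m)\le|\nu|$ and $D(1^m\cup\nu,1^{m+|\nu|})\le2|\nu|$ for all $m$ and $\nu$.
\end{lem}

\begin{proof}
Let $\psi$ be $1$-Lipschitz. Define $\Psi s_\lambda=\psi(\ell(\lambda))s_\lambda$, and let $T$ be multiplication by $p_k$. By the Murnaghan--Nakayama rule, the $(\lambda,\mu)$ entry of $[\Psi,T]$ in the Schur basis is $\pm(\psi(\ell(\lambda))-\psi(\ell(\mu)))$ if $\lambda/\mu$ is a border strip of size $k$. Otherwise it is zero.

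A nonzero entry requires $1\le\ell(\lambda)-\ell(\mu)\le k$, and then the south-west end of the strip is the box $(\ell(\lambda),1)$. So there is at most one such $\mu$ for a given $\lambda$, and there are at most $k$ such $\lambda$ for a given $\mu$. The absolute row sums are therefore at most $k$, and the absolute column sums are at most $k^2$. The Schur test gives $\|[\Psi,T]\|\le k^{3/2}$.

Let $v=p_\rho/\sqrt{z_\rho}$, $v'=p_{\rho\cup k}/\sqrt{z_{\rho\cup k}}$ and $b=k(m_k(\rho)+1)$. Then $Tv=\sqrt b\,v'$. Since $T^*=k\,\partial/\partial p_k$, we also have $T^*v'=\sqrt b\,v$. Hence
\[
 \E_{\rho\cup k}\psi(\ell)=b^{-1/2}\langle v',\Psi Tv\rangle
 =\langle v,\Psi v\rangle+b^{-1/2}\langle v',[\Psi,T]v\rangle .
\]
The first term on the right is $\E_\rho\psi(\ell)$, and the second is at most $k^{3/2}b^{-1/2}$ in absolute value. The last two assertions follow by adding parts one at a time.
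\end{proof}

Next we estimate the weights. Write $\rho=1^{n-j}\cup\nu$, where $\nu\vdash j$ has no part equal to $1$, and put $q=\bn/n$. Then
\begin{equation}\label{e-W}
 W_\rho=\sum_{\bj\le\bn}\bigl([x^\bj]p_\nu(x)\bigr)M(\bn-\bj),\qquad
 \frac{M(\bn-\bj)}{M(\bn)}=\frac{\prod_i(n_i)_{j_i}}{(n)_j},
\end{equation}
where $(n)_j$ is the falling factorial. If $j\le\sqrt n$, then $(n)_j\ge n^j/2$, and the last ratio is at most $2q^\bj$. If $j>\sqrt n$, we use $M(\bn-\bj)q^{\bn-\bj}\le1$ together with
\begin{equation}\label{e-types}
 M(\bn)q^\bn\ge(n+1)^{-d}.
\end{equation}
The latter holds because $\bn$ is a mode of the multinomial law with parameter $q$. In both cases the ratio is at most $2(j+1)^{2d}q^\bj$.

If $q_*\le1-\delta$, then $p_k(q)\le(1-\delta)^{k-1}\le(1-\delta)^{k/2}$ for $k\ge2$. Consequently
\[
 W_\rho\le2(j+1)^{2d}p_\nu(q)M(\bn)\le 2(j+1)^{2d}(1-\delta)^{j/2}M(\bn).
\]
There are only $e^{O(\sqrt j)}$ partitions of $j$. Moreover, \eqref{e-W} shows that $W_\rho/M(\bn)-p_\nu(q)\to0$ for each fixed $\nu$. Summation and dominated convergence give the following lemma. (For asymptotics of the stable count $a(\bn)$, see also \cite{RWZ}.)

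\begin{lem}\label{lem-weights}
If $\max n_i\le(1-\delta)n$, then
\[
 M(\bn)\le a(\bn)\le\sum_{\rho\vdash n}\bigl(1+n-m_1(\rho)\bigr)W_\rho\le C(d,\delta)M(\bn).
\]
If $n\to\infty$ and $\bn/n\to q$ with $q_*<1$, then $a(\bn)/M(\bn)\to\prod_{k\ge2}(1-p_k(q))^{-1}$.
\end{lem}

\section{$\mathbf{n<N^2/4}$}\label{s-below}

A diagram with $\lambda_1>N$ contains a box $(i,j)$ with $j-i=N$, and such boxes can be counted exactly. For $w>1$ put
\[
 \tau_k=w^k+w^{-k}-2,\qquad \Theta_\lambda(w)=1+\tau_1\sum_{(i,j)\in\lambda}w^{j-i}.
\]
Then
\begin{equation}\label{e-content}
 \E_\rho\Theta_\lambda(w)=\prod_{k\ge1}\sum_{j=0}^{m_k(\rho)}\binom{m_k(\rho)}j\frac{(\tau_k/k)^j}{j!}.
\end{equation}
This follows from a known vertex operator formula \cite{LT}, and we include a proof in the Appendix. Multiply \eqref{e-content} by $p_\rho(x)$, sum over $\rho$, and use $\sum_m\binom mja^m=a^j(1-a)^{-j-1}$. For $x_i\ge0$ with $\sum x_i<1$, the result is
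\begin{equation}\label{e-gg}
 \sum_{\bn,\lambda}g_\lambda(\bn)\Theta_\lambda(w)x^\bn
 =\prod_{k\ge1}\frac1{1-p_k(x)}\exp\Bigl(\frac{\tau_k}k\,\frac{p_k(x)}{1-p_k(x)}\Bigr).
\end{equation}
All terms are nonnegative. This generating function also governs the first term of Murthy's giant graviton expansion \cite{Mu}.

Fix $u>0$ and $q_0<e^{-2u}$, and take $w=e^{2u}$, so that $\tau_1=4\sinh^2u$. Let $q$ be any probability vector with $q_*\le q_0$, and put $x=e^{-h}q$ with $h>0$. For $k\ge2$ we have $p_k(x)\le q_0^{k-1}$ and $\tau_k\le w^k$. Since $wq_0<1$, the product of the factors with $k\ge2$ in \eqref{e-gg} is bounded independently of $h$ and $q$. The factor with $k=1$ is at most $(1+1/h)e^{\tau_1/h}$. On the left side, $\Theta_\lambda(w)\ge\tau_1w^N$ whenever $\lambda_1>N$. We keep only the terms of total degree $n$, use \eqref{e-mix}, and choose $h=\sqrt{\tau_1/n}$. This proves the following.

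\begin{lem}\label{lem-rel}
Let $u>0$ and $q_0<e^{-2u}$. For all $n,N\ge1$ and all probability vectors $q$ with $q_*\le q_0$,
\[
 \sum_{|\bn|=n}q^\bn r_N(\bn)\le C(u,q_0)\sqrt n\,\exp\bigl(-2uN+4\sqrt n\sinh u\bigr).
\]
\end{lem}

The restriction $q_*<e^{-2u}$ is the source of the transition in Theorem \ref{thm2}.

\section{$\mathbf{n>N^2/4}$}\label{s-above}

We use a theorem of Hiai and Petz \cite{HP}. Under Haar measure, $\sigma_U$ satisfies a large deviation principle in the weak topology, with speed $N^2$ and rate function
\[
 -\iint\log|z-z'|\,d\sigma(z)\,d\sigma(z')=\cE(\sigma).
\]
The space of probability measures on the circle is compact. On this space $A_x$ is continuous for $x<1$, $\cE$ is lower semicontinuous, and $\sigma\mapsto G_\sigma(t)$ is upper semicontinuous. Also $0\le G_\sigma(t)\le(1+t)\log2$. So the maximum in \eqref{e-var} is attained. The first lemma holds for all values of $c$.

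\begin{lem}\label{lem-var}
If $n_i/N^2\to c_i>0$ for each $i$, then $N^{-2}\log a_N(\bn)\to\cS(\bc)$.
\end{lem}

\begin{proof}
\emph{Upper bound.} Let $\epsilon>0$. By \eqref{e-B}, $B_m(U)\le x^{-m}e^{N^2A_x(\sigma_U)}$. Given $\sigma$, choose $x_i$ that nearly attain $G_\sigma(c_i)$. Then $\sigma$ has a closed neighbourhood $\mathcal O$ such that, for large $N$,
\[
 \prod_iB_{n_i}(U)\le\exp\Bigl(N^2\Bigl(\sum_iG_\sigma(c_i)+\epsilon\Bigr)\Bigr)\quad\text{if }\sigma_U\in\mathcal O,
\]
and $\PP(\sigma_U\in\mathcal O)\le\exp(-N^2(\min(\cE(\sigma),1/\epsilon)-\epsilon))$. Cover the space by finitely many such neighbourhoods, use \eqref{e-B}, and let $\epsilon\to0$.

\emph{Lower bound.} Fix a maximizer $\sigma$ and $\epsilon>0$. Put $\alpha_x(\sigma)=\sum_kx^k|\sigma_k|^2$. We can choose $x_i\in(0,1)$ such that $\alpha_i:=\alpha_{x_i}(\sigma)$ satisfies
\begin{equation}\label{e-choice}
 \alpha_i<c_i,\qquad A_{x_i}(\sigma)-\alpha_i\log x_i\ge G_\sigma(c_i)-\epsilon .
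\end{equation}
Indeed, if $\alpha_x(\sigma)=c_i$ has a root in $(0,1)$, take $x_i$ slightly below it. If not, take $x_i$ close to $1$.

Let $\eta>0$ satisfy $\alpha_i+2\eta<c_i$ for all $i$. Let $\mathcal O$ be an open neighbourhood of $\sigma$ on which each $A_{x_i}$ and each $\alpha_{x_i}$ is within $\eta$ of its value at $\sigma$. For fixed $U$, the numbers $x^mB_m(U)e^{-N^2A_x(\sigma_U)}$, $m\ge0$, form a probability distribution. By \eqref{e-B}, its mean is $N^2\alpha_x(\sigma_U)$ and its variance is at most $N^2\sum_kkx^k$. Let $\mathcal K$ be the set of multidegrees $\bk$ with $|k_i-N^2\alpha_i|\le2\eta N^2$ for all $i$. Apply Chebyshev's inequality for each $U$ with $\sigma_U\in\mathcal O$, and integrate. For large $N$ we get
\[
 \sum_{\bk\in\mathcal K}x^\bk a_N(\bk)\ge\frac12\,\PP(\sigma_U\in\mathcal O)
 \exp\Bigl(N^2\Bigl(\sum_iA_{x_i}(\sigma)-d\eta\Bigr)\Bigr).
\]
For large $N$ every $\bk\in\mathcal K$ satisfies $\bk\le\bn$, so $a_N(\bk)\le a_N(\bn)$ by Lemma \ref{lem-mono}. Moreover $x^\bk\le\prod_i x_i^{N^2(\alpha_i-2\eta)}$ and $|\mathcal K|=O(N^{2d})$. Apply the large deviation lower bound, let $\eta\to0$, and use \eqref{e-choice}. This gives $\liminf N^{-2}\log a_N(\bn)\ge\cS(\bc)-d\epsilon$.
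\end{proof}

The functional in \eqref{e-var} involves all Fourier modes. The next lemma shows that the weights of the modes $k\ge2$ do not affect the leading behaviour at the threshold. The reason is that the positivity of $\sigma$ is first felt on a very short arc, and hence at high frequencies.

\begin{lem}\label{lem-Phi}
Let $\gamma_k\in[0,1)$ for $k\ge2$, with $\gamma_k\to0$. Put
\[
 Q(\sigma)=\sum_{k\ge2}(1-\gamma_k)\frac{|\sigma_k|^2}k,\qquad
 \Phi(b)=\sup_\sigma\bigl(b|\sigma_1|^2-Q(\sigma)\bigr).
\]
Then $\Phi(b)\le b/4+(1/3+o(1))b^{3/2}$ as $b\downarrow0$.
\end{lem}

\begin{proof}
After a rotation, $\sigma_1=\frac12+\delta\ge0$. We first show that, uniformly in $\sigma$,
\begin{equation}\label{e-Q}
 Q(\sigma)\ge(\tfrac43-o(1))\delta^3\qquad\text{as }\delta\downarrow0 .
\end{equation}
Let $y=\sqrt{8\delta}$ and $\varphi(\theta)=(1-(\theta-\pi)^2/y^2)_+^{3/2}$ for $0\le\theta\le2\pi$. By Poisson's integral for the Bessel function $J_2$,
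\[
 \varphi=\varphi_0+2\sum_{k\ge1}\varphi_k\cos k\theta,\qquad
 \varphi_k=(-1)^k\frac{3y}2\,\frac{J_2(ky)}{(ky)^2},\qquad \varphi_0=\frac{3y}{16},
\]
and the series converges absolutely. From $J_2(y)/y^2=\frac18-\frac{y^2}{96}+O(y^4)$ we obtain
\[
 -\varphi_0-2\sigma_1\varphi_1=\frac{3y}{16}\Bigl(2\delta-\frac{y^2}{12}+O(\delta^2)\Bigr)=\frac{y\delta}4(1+O(\delta)).
\]
Since $\int\varphi\,d\sigma\ge0$, this quantity is at most $2\sum_{k\ge2}\varphi_k\operatorname{Re}\sigma_k$. The Cauchy--Schwarz inequality gives
\[
 \frac{\delta^3}2(1+O(\delta))\le4Q(\sigma)\sum_{k\ge2}\frac{k\varphi_k^2}{1-\gamma_k}.
\]
The last sum equals $\frac94y\sum_{k\ge2}J_2(ky)^2(ky)^{-3}(1-\gamma_k)^{-1}$. Each of its terms tends to $0$ with $y$, and $\gamma_k\to0$. So it converges to
\[
 \frac94\int_0^\infty\frac{J_2(t)^2}{t^3}\,dt=\frac94\cdot\frac1{24}=\frac3{32},
\]
by the Weber--Schafheitlin formula \cite[\S13.41]{Wa}. This proves \eqref{e-Q}.

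Given $\eta\in(0,\frac13)$, choose $\delta_0\in(0,\eta)$ such that $Q\ge(\frac43-\eta)\delta^3$ for $0<\delta\le\delta_0$. If $\delta\le0$, then $b\sigma_1^2-Q\le b/4$. If $\delta>\delta_0$, mixing $\sigma$ with the uniform measure lowers $\delta$ to $\delta_0$ and does not increase $Q$. Hence $Q\ge\delta_0^3$, and $b\sigma_1^2-Q<0$ for small $b$. In the remaining case,
\[
 b\sigma_1^2-Q\le \frac b4+\max_{\delta>0}\Bigl(b(1+\eta)\delta-(\tfrac43-\eta)\delta^3\Bigr)
 =\frac b4+\bigl(\tfrac13+O(\eta)\bigr)b^{3/2}. \qedhere
\]
\end{proof}

\section{{\bf General Free Theories}}\label{s-gen}

In the setting of Theorem \ref{thm4}, the Molien--Weyl formula and \eqref{e-mom} give
\begin{equation}\label{e-MW2}
 Z_N(x)=\int\exp\Bigl(\sum_{k\ge1}\frac{f_k(x)}k|\Tr U^k|^2\Bigr)dU
 =\sum_\rho\prod_if_{\rho_i}(x)\,\PP_\rho(\ell\le N).
\end{equation}
The size of $\rho$ is no longer determined by the degree, and we recover it by a renewal argument.

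Let $S_m$ be the random walk, started at $0$, whose steps equal $j$ with probability $x_H^j[x^j]f(x)$. The steps are positive and aperiodic, with mean $\kappa$ and finite variance. For a partition $\nu$ with no part equal to $1$, put $\omega(\nu,j)=x_H^j[x^j]\prod_if_{\nu_i}(x)$. Since $f(x_H^k)\le x_H^{k-1}$,
\[
 \sum_{\nu,j}|\omega(\nu,j)|\le\prod_{k\ge2}\frac1{1-f(x_H^k)}<\infty,\qquad \sum_{\nu,j}\omega(\nu,j)=K .
\]
Writing $\rho=1^m\cup\nu$ in \eqref{e-MW2}, we find
\begin{equation}\label{e-renew}
 x_H^nb_N(n)=\sum_{\nu,j}\omega(\nu,j)\sum_{m\ge0}\PP(S_m=n-j)\,\PP_{1^m\cup\nu}(\ell\le N).
\end{equation}
The inner sum is at most $1$, because the walk is strictly increasing.

\begin{lem}\label{lem-gen}
\emph{(i)} The numbers $x_H^nb_N(n)$ are bounded. For fixed $\nu$ and $j$, the inner sum in \eqref{e-renew} equals
\[
 \frac1\kappa F\Bigl(\frac{N-2\sqrt{n/\kappa}}{(n/\kappa)^{1/6}}\Bigr)+o(1)
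\]
as $n\to\infty$, uniformly in $N$.

\emph{(ii)} As $h\downarrow0$, $\ \limsup_{N\to\infty}N^{-2}\log Z_N(x_He^h)\le\kappa h/4+O(h^{3/2})$.
\end{lem}

\begin{proof}
(i) Boundedness follows from \eqref{e-renew}. By the renewal theorem, $\sum_m\PP(S_m=n-j)\to1/\kappa$. By Chebyshev's inequality and the monotonicity of the walk, the terms with $|m-n/\kappa|>n^{3/5}$ contribute $o(1)$. For the other terms, $\sqrt m-\sqrt{n/\kappa}=O(n^{1/10})=o(n^{1/6})$. By Lemma \ref{lem-stab} and \eqref{e-bdj}, the law of $(\ell-2\sqrt m)/m^{1/6}$ under $\PP_{1^m\cup\nu}$ converges to $F$ as $m\to\infty$. Since $F$ is continuous, the distribution functions converge uniformly.

(ii) Choose $h_0>0$ with $x_He^{2h_0}<1$, and put $\gamma_k=f((x_He^{h_0})^k)$ for $k\ge2$. Then $\gamma_k<1$, $\gamma_k\to0$, and $f_k(x_He^h)\le\gamma_k$ for $0<h\le h_0$. Varadhan's lemma, applied to the integral in \eqref{e-MW2}, bounds the upper limit by $\Phi(b)$ with $b=f(x_He^h)-1=\kappa h+O(h^2)$. Now use Lemma \ref{lem-Phi}.
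\end{proof}

\section{{\bf Proofs of the Main Theorems}}\label{s-pf}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{e-mix} and Lemma \ref{lem-stab}, the left side of \eqref{e-W1} is at most
\[
 \frac1{a(\bn)}\sum_\rho W_\rho\,D(\rho,1^n)\le\frac2{a(\bn)}\sum_\rho\bigl(n-m_1(\rho)\bigr)W_\rho .
\]
This is bounded, by Lemma \ref{lem-weights}. So a random variable with distribution function $N\mapsto a_N(\bn)/a(\bn)$ can be coupled to $L_n$ with bounded expected difference. After centring by $2\sqrt n$ and dividing by $n^{1/6}$, it converges in law to $F$, by \eqref{e-bdj}. The hypothesis on $n$ means that $N=2\sqrt n+(t+o(1))n^{1/6}$, and this gives the first limit in \eqref{e-tw}. The second follows from Lemma \ref{lem-weights}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put $u_*=\frac12\log(1/q_*)$, so that $\xi_*=2\cosh u_*$. The claimed limit equals
\[
 J=\sup_{0<u<u_*}(2u\xi-4\sinh u).
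\]
For $0<u<u_*$, apply Lemma \ref{lem-rel} with the probability vector $\bn/n$. By \eqref{e-types} and $a(\bn)\ge M(\bn)$, we get $r_N(\bn)/a(\bn)\le\exp(-(J+o(1))\sqrt n)$.

For the reverse inequality, let $n_1$ be the largest partial degree, and let $j=\lfloor(\xi-\xi_*)_+\sqrt n\rfloor$. Apply Lemma \ref{lem-mono} $j$ times, and then keep only the cycle type $1^{n-j}$ in \eqref{e-mix}. This gives
\[
 r_N(\bn)\ge r_{N-j}(\bn-j\be_1)\ge M(\bn-j\be_1)\,\PP(L_{n-j}>N-j).
\]
Since $j=O(\sqrt n)$, \eqref{e-W} gives $M(\bn-j\be_1)=M(\bn)q_*^je^{o(\sqrt n)}$. Also $a(\bn)\le CM(\bn)$, by Lemma \ref{lem-weights}. Finally, $(N-j)/\sqrt{n-j}\to\min(\xi,\xi_*)>2$. By \eqref{e-upper} and the continuity of $I$, the last probability is $\exp(-(I(\min(\xi,\xi_*))+o(1))\sqrt n)$. Together these bounds give $r_N(\bn)/a(\bn)\ge\exp(-(J+o(1))\sqrt n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
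The limit \eqref{e-var} is Lemma \ref{lem-var}. To bound $\cS$ from above, take $x=e^hq_i$ in the definition of $G_\sigma(c_i)$, with $h\ge0$ small. Then
\[
 \cS(\bc)\le cH(q)-ch+\sup_\sigma\sum_{k\ge1}\bigl(e^{kh}p_k(q)-1\bigr)\frac{|\sigma_k|^2}k .
\]
The choice $h=0$ gives $\cS(\bc)\le cH(q)$. Now choose $h_0>0$ with $e^{2h_0}q_*<1$. Lemma \ref{lem-Phi} applies with $\gamma_k=e^{kh_0}p_k(q)$ and $b=e^h-1$. It yields
\[
 \cS(\bc)\le cH(q)-(c-\tfrac14)h+(\tfrac13+o(1))h^{3/2},\qquad h\downarrow0,
\]
where the $o(1)$ does not depend on $c$. Hence $\cS(\bc)<cH(q)$ for all $c>\frac14$. Taking $h=4(c-\frac14)^2$ gives the upper bound in \eqref{e-third}.

For the lower bounds, suppose that $|\sigma_1|^2=c$. Then $A_x(\sigma)\ge cx$, so
\[
 G_\sigma(c_i)\ge\inf_{x>0}(cx-c_i\log x)=c_i-c_i\log q_i .
\]
Thus
\begin{equation}\label{e-low}
 \cS(\bc)\ge cH(q)+c-\cE(\sigma).
\end{equation}
If $c\le\frac14$, the probability measure $(1+2\sqrt c\cos\theta)\,d\theta/2\pi$ has $\cE=c$. Hence $\cS(\bc)=cH(q)$.

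If $\frac14<c<1$, put $\gamma=1/(2-2\sqrt c)>1$ and take the Gross--Witten measure
\[
 d\sigma=\frac\gamma\pi\cos\frac\theta2\,\Bigl(\frac1\gamma-\sin^2\frac\theta2\Bigr)_+^{1/2}d\theta,\qquad|\theta|\le\pi .
\]
Under $\sigma$, the variable $\sin(\theta/2)$ has the semicircle law of radius $\gamma^{-1/2}$. So $\sigma_1=1-1/(2\gamma)=\sqrt c$. By \cite[Lemma 4.3]{BDJ}, on the support of $\sigma$ we have
\[
 2\int\log|e^{i\theta}-z|\,d\sigma(z)+\gamma\cos\theta-\gamma+\log\gamma+1=0 .
\]
Integrating against $\sigma$ gives $\cE(\sigma)=\frac14+\frac12\log\gamma$. With $\sqrt c=\frac12+\delta$,
\[
 c-\cE(\sigma)=\delta+\delta^2+\tfrac12\log(1-2\delta)=-\tfrac43\delta^3+O(\delta^4).
\]
Since $c-\frac14=\delta+\delta^2$, \eqref{e-low} gives the lower bound in \eqref{e-third}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Part (i) follows from \eqref{e-renew}, Lemma \ref{lem-gen} (i) and dominated convergence. For (ii), let $|\zeta|\le R$ and write
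\[
 N^{-2}Z_N(x_He^{\zeta/N^2})=N^{-2}\sum_{n\ge0}x_H^nb_N(n)e^{\zeta n/N^2}.
\]
For fixed small $h>0$ and large $N$, the terms with $n>\kappa N^2$ contribute at most $Z_N(x_He^h)e^{-\kappa hN^2+\kappa R}$ in absolute value. This tends to $0$, by Lemma \ref{lem-gen} (ii).

In the remaining terms, $x_H^nb_N(n)$ is bounded. By (i), if $n/N^2\to s>0$, it tends to $K/\kappa$ when $s<\kappa/4$ and to $0$ when $s>\kappa/4$. So the sum converges, uniformly in $|\zeta|\le R$, to
\[
 \frac K\kappa\int_0^{\kappa/4}e^{\zeta s}ds=K\,\frac{e^{\kappa\zeta/4}-1}{\kappa\zeta}.
\]
The statement about the zeros follows from Hurwitz's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $f_B=dx$ and $f_F=0$, so that $x_H=1/d$, $\kappa=1$ and $b_N(n)=\sum_{|\bn|=n}a_N(\bn)$. The products $X_{i_1}\cdots X_{i_n}$ are equivariant maps. Counting all such maps and using $B_m\ge0$, we get
\[
 \pi_N(n)\le\sum_{|\bn|=n}\int|\Tr U|^2\prod_iB_{n_i}(U)\,dU\le N^2b_N(n)\le N^2d^ne^{-hn}Z_N(e^h/d).
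\]
If $\xi<2$, then $n/N^2\to\xi^{-2}>1/4$. For small fixed $h>0$ the right side is $o(d^n)$, by Lemma \ref{lem-gen} (ii).

Now let $\xi>2$ and $m=\lceil3\log_dn\rceil$. All but at most $nd^{n-m}$ of the words $v$ of length $n$ avoid the factor $X_2^m$. For these words the cyclic word $vX_1X_2^mX_1$ determines $v$, because it contains $X_2^m$ exactly once. So $v\mapsto\Tr(vX_1X_2^mX_1)$ maps the identities spanned by these words injectively to trace relations. Hence
\[
 d^n-\pi_N(n)\le nd^{n-m}+\sum_{|\bn|=n+m+2}r_N(\bn).
\]
Apply Lemma \ref{lem-rel} with $q=(1/d,\dots,1/d)$, and with $u$ so small that $e^{2u}<d$ and $2u\xi>4\sinh u$. The last sum is then at most $d^{n+m+2}e^{-\epsilon\sqrt n}$ for some $\epsilon>0$ and all large $n$. This is $o(d^n)$.
\end{proof}

\appendix
\section{}

We prove \eqref{e-content}. For a symmetric function $\phi$, let $\phi[z]$ be obtained from $\phi$ by replacing each $p_k$ with $p_k+(w^k-1)z^{-k}$. Define a degree-preserving operator $\mathcal D$ by
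\[
 \mathcal D\phi=[z^0]\,\exp\Bigl(\sum_{k\ge1}\frac{1-w^{-k}}k\,p_kz^k\Bigr)\phi[z].
\]
We claim that $\mathcal Ds_\lambda=\Theta_\lambda(w)s_\lambda$. It suffices to check this in $R\ge|\lambda|$ variables $y_1,\dots,y_R$. Let $\Delta$ be their Vandermonde determinant, and let $T_i$ replace $y_i$ by $wy_i$. Consider the rational function
\[
 \frac{\phi[z]}z\prod_{j=1}^R\frac{w-y_jz}{1-y_jz}.
\]
Its residue at $z=0$ is $w^R\mathcal D\phi$, and its residue at $z=1/y_i$ is $-(w-1)\Delta^{-1}T_i(\Delta\phi)$. At infinity it equals $\phi/z+O(z^{-2})$. Therefore
\[
 w^R\mathcal D\phi=\phi+(w-1)\Delta^{-1}\sum_iT_i(\Delta\phi).
\]
Now $\Delta s_\lambda=\det(y_i^{\lambda_j+R-j})$ is an eigenfunction of $\sum_iT_i$, with eigenvalue $\sum_jw^{\lambda_j+R-j}$. So $s_\lambda$ is an eigenfunction of $\mathcal D$, with eigenvalue
\[
 w^{-R}+(w-1)\sum_{j=1}^Rw^{\lambda_j-j}=1+(w-1)\sum_jw^{-j}(w^{\lambda_j}-1)=\Theta_\lambda(w).
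\]
This proves the claim.

It follows that $\E_\rho\Theta_\lambda(w)=\langle\mathcal Dp_\rho,p_\rho\rangle/z_\rho$, which is the coefficient of $p_\rho$ in $\mathcal Dp_\rho$. To obtain this coefficient we must, for each $k$, remove some number $j$ of the factors $p_k$ in forming $p_\rho[z]$, and then restore them from the exponential. The weight of doing so is
\[
 \binom{m_k(\rho)}j(w^k-1)^j\,\frac{(1-w^{-k})^j}{k^jj!}.
\]
Since $(w^k-1)(1-w^{-k})=\tau_k$, this gives \eqref{e-content}.

\end{document}
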